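# Uniform models for compressible ends and submanifolds of hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be a compact irreducible atoroidal submanifold of a hyperbolic 3-manifold whose boundary has bounded geometry. We prove that the universal cover of $Z$ is uniformly quasi-isometric to the convex hull of the Kleinian group uniformising $Z$ with the same boundary. We also prove that the volume of $Z$ and that of the convex core differ by a bounded amount. The boundary may compress on either side. As a consequence, the ends of a convex cocompact freely decomposable Kleinian group, beyond a surface of bounded geometry, are uniformly modelled on quasi-Fuchsian manifolds, whatever the conformal structure at infinity.

## 1. Introduction

The Ahlfors–Bers theory parametrises the convex cocompact structures on a compact 3-manifold $M$ by the Teichmüller space of $\partial M$. It does not describe the manifold attached to a given parameter. To study which sequences of parameters give convergent Kleinian groups, one wants such a description with constants independent of the parameter.

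For surface groups this is the model theorem of Minsky and Brock–Canary–Minsky [Mi, BCM]. Building on it, Brock, Bromberg, Canary and Lecuire characterised the convergent sequences [BBCL].

Much less is known when the boundary is compressible. Kim, Lecuire and Ohshika [KLO] proved Thurston's conjecture on function groups: a sequence of parameters tending to a doubly incompressible lamination gives a bounded sequence of groups. Their argument does not describe the ends. The methods used for surface groups rest on Thurston's uniform injectivity theorem, which fails for compressible pleated surfaces (see [Le]).

Models of compressible ends, with constants depending on the manifold, appear in Bowditch's work [Bo]. Uniform models were obtained under bounded combinatorics by Namazi [Na] and Brock–Minsky–Namazi–Souto [BMNS], and for random Heegaard splittings by Feller–Sisto–Viaggi [FSV]. Hamenstädt and Jäckel [HJ] proved length bounds for curves far from the disc sets. We shall obtain uniform models with no hypothesis on combinatorics or on distance to the disc sets.

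We need some notation. Let $Z$ be a compact 3-dimensional submanifold of a hyperbolic 3-manifold $N$, and let $m$ be a hyperbolic metric on $\partial Z$. We say that $(\partial Z,m)$ is *$L$-bounded* if:

- $m$ has area at most $L$ and injectivity radius at least $1/L$;
- the inclusion of $\partial Z$ extends to a smooth embedding into $N$ of the product $\partial Z\times[-1,1]$, which distorts lengths by a factor at most $L$.

If $Z$ is connected, irreducible and atoroidal, Thurston's uniformisation theorem and the Ahlfors–Bers theory give a convex cocompact representation $q(m)$ uniformising $Z$ with conformal boundary $m$. Our main theorem compares the two geometries on $Z$.

**Theorem 1.** *For every $L$ there is $K$ with the following property. Let $Z$ be a compact connected irreducible atoroidal submanifold of a hyperbolic 3-manifold, with non-empty $L$-bounded boundary $(\partial Z,m)$. Then:*

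1. *the volumes of $Z$ and of the convex core of $q(m)$ differ by at most $K$;*
2. *there is a $q(m)$-equivariant $K$-quasi-isometry from the universal cover of $Z$, with its path metric, to the convex hull of the limit set of $q(m)$.*

The map $\pi_1(Z)\to\pi_1(N)$ need not be injective. Nothing bounds the topology of $Z$, its volume, or the injectivity radius in its interior. Three cases show the range of the theorem.

- Any embedded product $S\times[0,1]$ with $L$-bounded boundary is uniformly modelled on a quasi-Fuchsian convex core, and hence on Minsky's model.
- The two sides of an $L$-bounded Heegaard surface are uniformly modelled on Schottky convex cores. The volumes of these cores add up to that of $N$, up to a bounded error.
- If $Z$ is the complement of a neighbourhood of a graph, we get a drilling theorem which, unlike that of Brock and Bromberg [BB], involves no short geodesics.

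Let $Q(m,X)$ be the quasi-Fuchsian manifold with conformal boundary $m$ and $X$. Let $Q^+(m,X)$ be the union of its convex core and the end facing $X$.

**Theorem 2.** *For every $L$ there is $K$ with the following property. Let $N$ be a convex cocompact hyperbolic 3-manifold. Let $M_0\subset N$ be a compact connected submanifold with $L$-bounded boundary such that $N-\operatorname{Int}M_0\cong\partial M_0\times[0,\infty)$. Let $E$ be a component of this product, $(S,m)$ its boundary, and $X$ its conformal structure at infinity. Then there is a $\pi_1(S)$-equivariant $K$-quasi-isometry between the universal covers of $E$ and $Q^+(m,X)$.*

Here $S$ may be compressible, and $X$ is arbitrary.

**Corollary 3.** *In Theorem 2, every $\gamma\in\pi_1(S)$ satisfies $\ell_N(\gamma)\le K\ell_{Q(m,X)}(\gamma)$. If $\gamma$ is freely homotopic within $E$ to a closed geodesic of $N$, then also $\ell_{Q(m,X)}(\gamma)\le K\ell_N(\gamma)$.*

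Thus Minsky's upper bounds on lengths [Mi] hold uniformly in compressible ends. The curves of a hierarchy from $m$ to $X$ have bounded length, and a subsurface with large projection has short boundary.

**Corollary 4.** *Let $M$ be compact, connected, irreducible and atoroidal. Let $Z_n$ be copies of $M$ in hyperbolic 3-manifolds, with non-empty $L$-bounded boundaries $m_n\in\mathcal T(\partial M)$. Then $(q(m_n))$ is bounded in $AH(M)$ if and only if a fixed finite generating set of $\pi_1(M)$ is represented by loops of bounded length in $Z_n$ with a common base point.*

By [KLO], both conditions hold when $m_n$ tends to a doubly incompressible lamination. Their theorem therefore also controls pieces which are not $\pi_1$-injective.

The proof of Theorem 1 has two parts. We first adapt the barycentre method of Besson, Courtois and Gallot [BCG] to manifolds with boundary, by stopping geodesic rays at random before they leave $Z$. This gives maps in both directions whose Jacobians exceed 1 by a function of bounded integral. Comparing them shows that the map to the uniformising manifold is uniformly Lipschitz on the thick part, outside a bounded number of balls. We then control those balls with $\mathbb R$-trees. As in the compactness theorems of Thurston and Morgan–Shalen [MS] and in [KLO], a degeneration would produce a surface which the topology forbids.

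We do not obtain a combinatorial characterisation of all convergent sequences. Our theorems require the cutting surface to lie in the thick part, and they give quasi-isometries rather than bi-Lipschitz homeomorphisms. The constant in part 2 of Theorem 1 is not effective.

**Plan of the paper:** Section 2 collects background and a lemma on surfaces. Section 3 constructs the barycentre map and proves the volume estimate. Section 4 treats the exceptional balls. Section 5 constructs a coarse inverse and deals with Margulis tubes, completing the proof of Theorem 1. Section 6 deduces Theorem 2 and the corollaries.

## 2. Preliminaries

### 2.1. Some notations

Manifolds are oriented, and hyperbolic manifolds are complete and connected. Atoroidal means that the fundamental group contains no $\mathbb Z^2$. Unless we say otherwise, *constants* and *bounded* quantities depend only on $L$. The letter $C$ denotes a constant which may change.

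We call the image of $\partial Z\times[-1,1]$ the *collar*, and write $Z^+$ for its union with $Z$. We fix a constant $r>0$ such that the $100r$-neighbourhood of $\partial Z$ lies in the middle half of the collar. This neighbourhood has bounded volume, and its injectivity radius is bounded below.

### 2.2. The uniformising manifold

Put $\rho=q(m)$ and $N'=\mathbb H^3/\rho(\pi_1Z)$. Since $m$ has no short curves, the Schwarzian derivative of the projective boundary of $N'$ is bounded, by the Kra–Maskit inequality. Epstein's formulas then have the following consequence (see [BBB, §§2.1, 2.4]).

For a suitable constant $t$, the Epstein surface of the metric $e^tm$ bounds a compact convex submanifold $Z'\subset N'$ containing the convex core. The neighbouring Epstein surfaces form a collar of bounded distortion. Points of $Z'$ outside the convex core lie within bounded distance both of that core and of $\partial Z'$.

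It therefore suffices to prove Theorem 1 with $Z'$ in place of the convex core. After increasing $L$, both $Z$ and $Z'$ have $L$-bounded boundary. There is an orientation-preserving diffeomorphism $h:(Z^+,Z)\to(Z'^+,Z')$ which induces $\rho$ and is $L$-bi-Lipschitz between the collars. We have no control of $h$ elsewhere.

### 2.3. Thin parts and geometric limits

The *$\eta$-thin part* consists of the points lying on essential loops shorter than $\eta$. We write $Z_\eta$ for the complement in $Z$ of the $\eta$-thin part of $N$.

Fix a constant $\epsilon_0$ below the Margulis constant, so small that the components of the $\epsilon_0$-thin parts of $N$ and $N'$ lie at distance at least 3 from each other and from the collars. A thin component meeting $Z$ is then a tube contained in $Z$. Its core is primitive and of infinite order in $\pi_1(Z)$, since this holds in $\pi_1(N)$. For the same reason, distinct tubes have non-conjugate core subgroups.

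We use the following standard facts.

- For fixed $\eta$, the radius of an $\eta$-tube tends to infinity if and only if its core length tends to zero.
- A ball of fixed radius has volume tending to zero with the injectivity radius at its centre.
- In a thick part with its path metric, a ball of radius $R$ missing the boundary of $Z$ has volume at least $cR$. Here $c>0$ depends on the thickness.

If $N_n$ converges geometrically to $N_\infty$, we write $j_n$ for the almost isometric embeddings of larger and larger compact subsets of $N_\infty$ into $N_n$. A fixed loop is essential in $N_\infty$ if and only if its image under $j_n$ is essential for all large $n$.

### 2.4. $\mathbb R$-trees

In a torsion-free Kleinian group, maximal abelian subgroups are malnormal and virtually solvable subgroups are abelian. We need the following consequence of Guirardel's version [Gu, Theorem 5.1, Corollary 5.2] of the Rips–Bestvina–Feighn theory.

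**Theorem A** [Guirardel]. *Let $G$ be a finitely generated group whose abelian subgroups are finitely generated and whose maximal abelian subgroups are malnormal. Suppose that $G$ acts on an $\mathbb R$-tree with abelian arc stabilisers, with no global fixed point and no invariant line. Suppose that each of the subgroups $G_1,\dots,G_k$ fixes a point. Then $G$ acts on a simplicial tree, with no global fixed point and with virtually solvable edge stabilisers, so that each $G_i$ fixes a vertex.*

### 2.5. Surfaces with abelian image

For a hyperbolic 3-manifold $W$, let $W^0$ denote the complement of standard open cusp neighbourhoods.

**Lemma 2.1.** *Let $S\subset W^0$ be a compact connected properly embedded surface whose boundary curves, if any, are essential in $\partial W^0$. Suppose that $\pi_1(S)$ has abelian image in $\pi_1(W)$. Then $S$ is the frontier in $W^0$ of a compact connected region $R$ such that $\pi_1(R)$ has abelian image in $\pi_1(W)$ and $H_1(S)\to H_1(R)$ is onto. The region $R$ meets at most one component of $\partial W^0$, in annuli or in a whole torus.*

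*Proof.* Let $A$ be the image of $\pi_1(S)$. Let $A^+$ be the maximal abelian subgroup containing it, with $A^+=1$ if $A=1$. Let $V$ be $\mathbb H^3/A^+$, with its open cusp neighbourhood removed if $A^+$ is parabolic. Thus $V$ is $\mathbb R^3$, an open solid torus, or the product of $[0,\infty)$ with an open annulus or a torus.

The surface $S$ lifts to $V$. Its boundary lifts into $\partial V$, since the boundary curves represent non-trivial elements of $A$. As $H_2(V,\partial V;\mathbb Z/2)=0$, the lift is the frontier of a compact connected region $R$. The other horoballs are unbounded and miss the lift, so they miss $R$.

Suppose that another component of the preimage of $S$ meets $R$. It then lies in $R$ and is compact. If $A\ne1$, this makes $A^+$ meet $gAg^{-1}$ non-trivially for some $g\notin A^+$, contradicting malnormality. If $A=1$, an isometry maps $R$ properly into itself, which is impossible.

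Hence $R$ covers the closure of a component of $W^0-S$. The degree is one, as we see along the frontier, so $R$ embeds. Finally, $V-R$ contains the complement of a compact set and therefore carries $H_1(V)$. The Mayer–Vietoris sequence shows that $H_1(S)\to H_1(R)$ is onto. ∎

## 3. Stopped rays and barycentres

The barycentre method starts from the visual measures of $\mathbb H^3$. The universal cover of $Z$ need not embed in $\mathbb H^3$, but we can follow geodesic rays in it until they approach the boundary. Asymptotic rays converge exponentially, so stopping them costs very little.

**Proposition 3.1.** *Let $Z\subset N$ be compact and connected, with $L$-bounded boundary. Let $f_0$ be a smooth map from $Z^+$ to a hyperbolic 3-manifold which is $L$-Lipschitz on the collar. There are a Lipschitz map $F$ homotopic to $f_0|_Z$ relative to $\partial Z$, a function $e\ge0$, and a set of* bad points *at distance at least $r$ from $\partial Z$, such that:*

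- **a)** $|\operatorname{Jac}F|\le1+e$ *and* $\int_Ze\le C$;
- **b)** $|dF|\le C_0$ *away from the bad points;*
- **c)** $|\operatorname{Jac}F|\le0.95(1+e)$ *within distance $r_1$ of each bad point.*

*Here $C$, $C_0\ge1$ and $r_1\le r/10$ are positive constants.*

*Proof.* **The random point.** Choose $\delta\in(0,1)$ with $\delta^2\operatorname{vol}Z\le1$. Let $A$ be the $20r$-neighbourhood of $\partial Z$. Take a smooth function $\theta:Z^+\to[\delta,\pi/2]$ with bounded gradient, equal to $\pi/2$ within $10r$ of $\partial Z$ and to $\delta$ outside $A$. Fix a smooth $\chi:\mathbb R\to[0,1]$, equal to 0 on $(-\infty,0]$ and to 1 on $[1,\infty)$.

Given $x\in\tilde Z$, choose a geodesic ray $c$ from $x$ with uniformly distributed direction. Independently, choose a uniformly distributed coset $\{t_j\}$ of $r\mathbb Z$ in $\mathbb R$. At each positive time $t_j$, in order, stop with probability $\sin^2\theta_j$, where
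$$\theta_j=\chi(t_j/r)\,\theta(c(t_j)).$$
Put $\theta_j=0$ when $t_j\le0$. The ray stops almost surely, and it does so before leaving the $2r$-neighbourhood of $\tilde Z$ in $\tilde Z^+$.

If it stops at $c(t_j)$, choose a point $y$ with density $\beta(c(t_j),y)^2$. Here $\beta$ is a fixed smooth radial function of $L^2$-norm one, supported in the ball of radius $r$. Put $p=\tilde f_0(y)\in\mathbb H^3$. The law of $p$ depends equivariantly on $x$.

**Dependence on $x$.** Use the developing map to identify directions with points $\xi\in\partial\mathbb H^3$. Let $B_\xi$ be the Busemann function, normalised at a fixed origin. The law of $\xi$ is $e^{-2B_\xi(x)}d\xi$. Write
$$t_j=B_\xi(x)+(j+u)r,$$
with $u$ uniform in $[0,1)$.

For fixed $(\xi,u,j)$, the point $c(t_j)$ stays on one horosphere as $x$ varies. A variation $v$ of $x$ therefore moves $c(t_j)$ at speed at most $e^{-t_j}|v|$, and changes $t_j$ at rate at most $|v|$.

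Record $y$ by its developed image. The square root of the joint density of $(\xi,u,j,y)$ is
$$\Phi_x=e^{-B_\xi(x)}\Big(\prod_{i<j}\cos\theta_i\Big)\sin\theta_j\ \beta(c(t_j),y).$$
Asymptotic rays from nearby points remain close inside $\tilde Z^+$ until they stop. Thus $p$ is a function of $(\xi,u,j,y)$ which is locally independent of $x$. The tails in $j$ decay exponentially, so $\Phi$ is a $C^1$ map into the unit sphere of $L^2$.

The derivative of $\Phi$ has three contributions: from the law of $\xi$, from the stopping amplitudes, and from $\beta$. They are orthogonal, because the conditional amplitudes have norm one.

The first has squared norm $\mathbb E\,dB_\xi(v)^2=|v|^2/3$. The second has squared norm
$$\mathbb E\sum_j\Big(\prod_{i<j}\cos^2\theta_i\Big)(\partial_v\theta_j)^2.$$
Each $|\partial_v\theta_j|$ is at most
$$C|v|\big(\delta\,1_{[0,r]}(t_j)+e^{-t_j}1_A(c(t_j))\big).$$
The third has squared norm at most $C|v|^2\,\mathbb E\sum_{t_j>0}\theta_j^2e^{-2t_j}$.

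Averaging over $u$, we obtain
$$\|\partial_v\Phi\|^2\le\frac{1+e_1(x)}3|v|^2,\qquad
e_1(x)=C\delta^2+C\,\mathbb E\int_0^\infty e^{-2t}1_A(c(t))\,dt. \tag{3.1}$$
In the last integral we let the ray run on in $N$. The function $e_1$ is bounded. Since the geodesic flow of $N$ preserves Liouville measure,
$$\int_Ze_1\le C\delta^2\operatorname{vol}Z+C\operatorname{vol}A\le C.$$

**The barycentre.** Put $b_p(z)=\log\cosh d(z,p)$. Then $|db_p|<1$ and $\operatorname{Hess}b_p=I-db_p\otimes db_p$. For a fixed $z_0$, the function
$$z\longmapsto\int\Phi_x^2\,\big(b_p(z)-b_p(z_0)\big)$$
is proper and strictly convex. Let $F(x)$ be its minimum point. The map $F$ is equivariant, and it is $C^1$ by the implicit function theorem.

Let $H=\int\Phi_x^2\,db_p\otimes db_p$, evaluated at $F(x)$. This form is positive semi-definite and has trace less than one. Differentiate the equation $\int\Phi_x^2\,db_p=0$ and apply Cauchy–Schwarz:
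$$|\langle(I-H)dF(v),w\rangle|\le\frac2{\sqrt3}(1+e_1)^{1/2}\,|v|\,\langle Hw,w\rangle^{1/2}. \tag{3.2}$$
If $a\ge b\ge c$ are the eigenvalues of $H$, it follows that
$$|\operatorname{Jac}F|\le(1+e_1)^{3/2}\,\frac8{3\sqrt3}\,\frac{\sqrt{abc}}{(1-a)(1-b)(1-c)}.$$

To bound the last fraction we may increase $c$ until $a+b+c=1$. Its denominator is then $(a+b)(b+c)(c+a)$, which is at least
$$\tfrac89(ab+bc+ca)\ge\tfrac89\sqrt{3abc}.$$
The denominator also equals $(b+c)(a+bc)$, which is at least $2a\sqrt{bc}$. Define $e$ by $1+e=(1+e_1)^{3/2}$. We get $|\operatorname{Jac}F|\le1+e$ everywhere, and
$$|\operatorname{Jac}F|\le\frac4{3\sqrt2}(1+e)\le0.95(1+e)\quad\text{when }a\ge\tfrac23.$$

By (3.2), $|dF|\le C/(1-a)$. The covariant derivative of $H$ along $F$ is at most $C(1+|dF|)$, so $(1-a)^2$ is $C$-Lipschitz. Call a point bad if $a\ge3/4$ there and its distance from $\partial Z$ is at least $r$. This gives (c), and it gives (b) at distance at least $r$ from the boundary.

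**Near the boundary.** If $x$ is within $r$ of $\partial Z$, the ray stops by time $2r$. The law of $p$ is then supported within bounded distance of $\tilde f_0(x)$. Hence $F(x)$ is within bounded distance of $\tilde f_0(x)$, the eigenvalue $a$ is bounded away from 1, and $|dF|$ is bounded.

On the $r/2$-neighbourhood of $\partial Z$, interpolate along geodesics between $F$ and $f_0$, and increase $e$ by a constant. The resulting map has all the required properties. ∎

From now on, $F:Z\to N'$ is the map obtained from $f_0=h$.

**Lemma 3.2.**

1. *We have $|\operatorname{vol}Z-\operatorname{vol}Z'|\le C$.*
2. *Outside a set of bounded volume, each point of $Z'$ has exactly one preimage under $F$. Moreover $\operatorname{vol}F^{-1}(N'-Z')\le C$, and $\operatorname{vol}F^{-1}(U)\le\operatorname{vol}U+C$ for every measurable $U\subset N'$.*
3. *The bad points of $Z_\eta$ are covered by balls of radius $2r_1$, centred at such points, whose number is bounded in terms of $L$ and $\eta$.*

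*Proof.* Since $F$ is homotopic to $h$ relative to the boundary, $\int_Z\operatorname{Jac}F=\operatorname{vol}Z'$. Thus $\operatorname{vol}Z'\le\operatorname{vol}Z+C$. Applying Proposition 3.1 to $h^{-1}:Z'^+\to N$ gives the reverse inequality. This proves (1), and shows that
$$\int_Z(1+e-\operatorname{Jac}F)\le C. \tag{3.3}$$

The integrand is non-negative, and it is at least $0.05$ within $r_1$ of a bad point. A maximal $2r_1$-separated set of bad points of $Z_\eta$ gives (3).

By (3.3), $\int_Z|1-\operatorname{Jac}F|\le C$. The map $F$ has degree one over the interior of $Z'$. The area formula therefore gives
$$\int_{N'}\big(\#F^{-1}(y)-1_{Z'}(y)\big)\,dy\le C,$$
with a non-negative integrand. These two inequalities imply (2). ∎

This proves part 1 of Theorem 1.

## 4. Controlling the bad points

In this section we use the faithfulness of $\rho$.

**Proposition 4.1.** *For $\epsilon\le\epsilon_0$ there are $K=K(L,\epsilon)$, a union $D$ of at most $K$ balls of radius $K$ in $Z$, and a $K$-Lipschitz map $f:Z_\epsilon\to N'$ with the following properties. The set $D$ contains the bad points of $Z_\epsilon$. The map $f$ lifts $\rho$-equivariantly to the preimage of $Z_\epsilon$ in $\tilde Z$. It agrees with $F$ outside $D$ and on $\partial Z$.*

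*Proof.* Suppose not, and take examples $Z_n\subset N_n$, with data $\rho_n$ and $F_n$, for which $K=n$ fails. Cover the bad points of the $\epsilon/4$-thick parts by a bounded number of balls, using Lemma 3.2.

After extraction, the centres fall into clusters. Distances in $Z_n$ are bounded within a cluster and tend to infinity between clusters. It suffices to modify $F_n$ near each cluster, with bounds independent of $n$.

Fix a cluster, and let $N_\infty$ be a geometric limit based at one of its centres. Remove the cusps of the $\epsilon/2$-thin part to obtain $N_\infty^0$. Fix a non-principal ultrafilter; "almost all $n$" refers to it.

**A compact region.** There is a compact connected submanifold $B\subset N_\infty^0$ such that, for almost all $n$:

- **(B1)** $j_n(B)\subset\operatorname{Int}Z_n$, and the relative interior of $B$ contains the parts of the limiting balls which lie in $N_\infty^0$;
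- **(B2)** $B$ meets $\partial N_\infty^0$ in tori and essential annuli;
- **(B3)** the frontier of $B$ in $N_\infty^0$ lies in the $\epsilon/2$-thick part;
- **(B4)** no component of $N_\infty^0-B$ is both relatively compact and mapped into $Z_n$.

To construct it, join the balls by limits of arcs in $Z_n$ which keep a definite distance from $\partial Z_n$. Take a small neighbourhood of their union in $N_\infty^0$. Add the compact thin components that it meets. In each cusp boundary that it meets, add the whole torus, or one essential annulus containing the intersection. Thicken slightly. These additions are mapped into $Z_n$, because thin components meeting $Z_n$ lie inside it. Finally add the complementary components excluded by (B4).

The frontier is non-empty, since otherwise $N_n$ would be contained in $Z_n$. Let $S_1,\dots,S_k$ be its components. The maps $F_n$ are $C_0$-Lipschitz on $j_n(S_i)$.

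**A limit group.** Put $G=\pi_1(B)$, and write $\rho_n$ also for its induced representation. Choose a lift $\tilde S_i\subset\tilde B$ of each $S_i$, with stabiliser $G_i$, and a point on it. Let $z_{i,n}\in\mathbb H^3$ be the image of that point under the lift of $F_nj_n$. Fixed generators of $G_i$ move $z_{i,n}$ a bounded distance.

Let $\lambda_n$ be the diameter of the set consisting of the points $z_{i,n}$ and the translates of $z_{1,n}$ by fixed generators of $G$. Suppose that $\lambda_n$ is bounded for almost all $n$. Then we can extend $F_nj_n$ from the frontier over a fixed triangulation of $B$, by geodesic coning. The extensions are equivariant and uniformly Lipschitz, and give the required modification.

So suppose that $\lambda_n\to\infty$ along the ultrafilter. Let $\bar G$ be the quotient of $G$ by the elements killed by almost all $\rho_n$. Let $\bar G_i$ be the image of $G_i$.

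Maximal abelian subgroups of $\bar G$ are malnormal, and its virtually solvable subgroups are abelian. Both properties pass from the groups $\rho_n(G)$ to their ultraproduct.

Abelian subgroups of $\bar G$ are also finitely generated. Indeed, $\bar G$ embeds in $PSL_2$ of an ultrapower of $\mathbb C$, and it has no parabolic elements and no torsion. An abelian subgroup is therefore diagonalisable. Its eigenvalues are units of a finitely generated integral domain, and the unit group of such a ring is finitely generated [Sa].

**Claim 4.2.** *Let $S\subset B$ be a compact connected surface, properly embedded in $N_\infty^0$, whose boundary curves are essential. Suppose that $\pi_1(S)$ has abelian image in $\bar G$. Then $S$ is the frontier of a compact connected region $R\subset B$, and $\pi_1(S)$ and $\pi_1(R)$ have the same image in $\bar G$.*

*Proof.* The image of $\pi_1(S)$ in $\pi_1(N_n)$ is abelian for almost all $n$. Hence so is its image in $\pi_1(N_\infty)$. Lemma 2.1 gives a region $R\subset N_\infty^0$. We must show that it lies in $B$ and has abelian image in $\bar G$.

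Let $R_n$ be $j_n(R)$. If $R$ contains a whole boundary torus, add the thin region behind the image of that torus. The boundary $\Sigma_n$ of $R_n$ is a closed connected surface in $Z_n$. It consists of $j_n(S)$ and possibly some annuli lying in a tube.

The image of $\pi_1(\Sigma_n)$ in $\pi_1(Z_n)$ is abelian. Indeed, each annulus contributes a generator which conjugates a non-trivial element of the image of $\pi_1(S)$ to another such element, and malnormality applies.

Now apply Lemma 2.1 in the uniformising manifold of $Z_n$. It shows that $\Sigma_n$ bounds a compact region $R_n'\subset Z_n$ whose fundamental group has the same abelian image as $\pi_1(\Sigma_n)$.

If $R_n'\ne R_n$, these two regions are the two sides of $\Sigma_n$ in $N_n$. Then $N_n$ has finite volume, and its fundamental group is the abelian image of $\pi_1(R_n)$. This is impossible, so $R_n=R_n'$.

By (B4), $R\subset B$. The homomorphism $\pi_1(R)\to\bar G$ has abelian image, so it factors through $H_1(R)$. Since $H_1(S)\to H_1(R)$ is onto, the claim follows. ∎

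**The tree.** Rescale $\mathbb H^3$ by $\lambda_n^{-1}$ and take the ultralimit based at $z_{1,n}$. We obtain an action of $\bar G$ on an $\mathbb R$-tree, in which $\bar G_i$ fixes the limit $z_i$ of $z_{i,n}$.

Arc stabilisers are abelian. This is the usual consequence of the Margulis lemma: in torsion-free discrete groups, two elements which move both ends of a segment of length comparable to $\lambda_n$ by $o(\lambda_n)$ eventually commute. See [Ka, Theorem 10.24] and [KLO, §6].

Suppose that some $\bar G_i$ is abelian. Claim 4.2, applied to $S_i$, gives a region which is open and closed in $B$, and hence equals $B$. Then $k=1$ and $\bar G=\bar G_1$ fixes $z_1$. This contradicts the choice of $\lambda_n$.

Thus every $\bar G_i$ is non-abelian, and $z_i$ is its only fixed point. A global fixed point would equal every $z_i$, again contradicting the choice of $\lambda_n$. An invariant line would make $\bar G_1$ virtually abelian, and hence abelian.

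Theorem A now gives an action of $\bar G$ on a simplicial tree, with abelian edge groups and no global fixed point, in which each $\bar G_i$ fixes a vertex.

Choose an equivariant map from $\tilde B$ to this tree which sends each lift of each $S_i$ to a vertex and is transverse to the midpoints of edges. By (B2) and an innermost disc argument, we may assume that the preimage of the midpoints has no inessential curve on $\partial N_\infty^0$. This preimage projects to a compact surface $\Sigma\subset B$ disjoint from the frontier.

Claim 4.2 applies to every component of $\Sigma$. The resulting regions lie in $B\ne N_\infty^0$ and have disjoint connected frontiers, so they are nested or disjoint. Remove the maximal ones from $B$. What remains is a connected component $U$ of $B-\Sigma$.

By Claim 4.2, any excursion of a loop into a removed region can be replaced by a path on its frontier, without changing the element of $\bar G$. Hence $\pi_1(U)$ maps onto $\bar G$. But $\pi_1(U)$ fixes a vertex. This contradiction proves the proposition. ∎

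## 5. Margulis tubes and the inverse map

We first choose the thickness to which Proposition 4.1 will be applied.

**Lemma 5.1.** *There is a constant $\epsilon_1\le\epsilon_0$ such that $F$ maps $Z_{\epsilon_0}$, apart from a set of bounded volume, into the $\epsilon_1$-thick part of $N'$.*

*Proof.* Choose a constant $R$ such that every $R$-ball in $Z_{\epsilon_0}$ either reaches $\partial Z$ or has volume greater than $C+1$, with $C$ as in Lemma 3.2. For all $x$ outside a set of bounded volume, the $R$-ball about $x$ contains no bad point. Its image then lies in the $C_0R$-ball about $F(x)$. The latter ball either meets $\partial Z'$ or, by Lemma 3.2, has volume at least one. In both cases the injectivity radius at $F(x)$ is bounded below. ∎

Put $\epsilon=\epsilon_1/(10C_0)$, and take $f$ and $D$ from Proposition 4.1. From now on, *tubes of $Z$* are components of its $\epsilon$-thin part, and *tubes of $N'$* are components of its $\epsilon_1/4$-thin part. We write $\mathcal V$ for the union of the latter.

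**Lemma 5.2.** *Let $T$ be a tube of $Z$ with core $\gamma$. If $\rho(\gamma)$ has length at least $\eta$, the radius of $T$ is bounded in terms of $L$ and $\eta$.*

*Proof.* We may assume that the radius is at least one. Each point of $\partial T$ lies on a loop in $\partial T$, of length at most $2\epsilon$, representing a non-trivial power of $\gamma$. Hence $\rho(\gamma)$ has bounded length, and $f$ maps the outer unit collar of $\partial T$ into a bounded neighbourhood of its closed geodesic. Here bounds depend also on $\eta$.

By Lemma 3.2, the area of $\partial T$ is bounded. This flat torus therefore has a basis $e_1,e_2$ of loops of bounded length. They represent $\gamma^p$ and $\gamma^q$, and $|p|,|q|$ are bounded because $\rho(\gamma)$ has length at least $\eta$. The meridian $qe_1-pe_2$ thus has bounded length, which bounds the radius. ∎

### 5.1. Extending the map

Call a tube of $Z$ *large* if its radius exceeds both 2 and the bound of Lemma 5.2 for $\eta=\epsilon_1/4$. Call it *small* otherwise.

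If $T$ is large, then $\rho(\gamma)$ is the core of a tube $T'$ of $N'$. The loops used in Lemma 5.2 show that $f(\partial T)$ lies within bounded distance of $T'$.

For any tube $T$, a point of $\partial T$ at distance greater than $2\epsilon$ from $D$ is mapped into the tube $T'$ about $\rho(\gamma)$. This holds because $2C_0\epsilon<\epsilon_1/4$. The other points lie on a bounded number of tubes and have bounded total area.

We extend $f$ equivariantly over the tubes as follows.

- Over a small tube, use a uniformly Lipschitz extension by coning. If its boundary maps into $T'$, take the extension inside $T'$, using convexity.
- Over the unit collar inside a large tube, push $f(\partial T)$ along geodesics to its nearest point projection to $T'$. Map the rest of $T$ into $T'$.

Compose with the nearest point retraction onto the convex set $Z'$, and extend by $h$ over the outer collar. We get a map $f:Z^+\to Z'^+$ which induces $\rho$ and has degree one.

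Let $Z^\circ$ be $Z^+$ with the parts of the large tubes at depth greater than one removed. The map $f$ is uniformly Lipschitz on $Z^\circ$ and sends its complement into $\mathcal V$. Apart from a subset of $Z^\circ$ of bounded volume, every point satisfies $f=F$ or is mapped into $\mathcal V$. Lemma 3.2 therefore gives
$$\operatorname{vol}f^{-1}(U)\le\operatorname{vol}U+C\qquad\text{for }U\subset Z'^+-\mathcal V. \tag{5.1}$$

Let $W$ be the $\epsilon_1$-thick part of $Z'^+$. It lies at a definite distance from $\mathcal V$. Let $Y$ be the set of interior points of $W$ having exactly one preimage under $f$.

By Lemma 3.2 and the degree, $W-Y$ has bounded volume. By Lemmas 3.2 and 5.1 and inequality (5.1), so does $Z_{\epsilon_0}-f^{-1}(Y)$. Moreover, $Y$ and $f^{-1}(Y)$ contain the interiors of the outer collars. A large ball in a thick part either has large volume or reaches the boundary. It follows that $Y$ is uniformly dense in $W$, and that $f^{-1}(Y)$ is uniformly dense in $Z^\circ$.

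### 5.2. The inverse

**Lemma 5.3.** *Let $y,y'\in\tilde Z'^+$ lie over $Y$. Suppose that they are joined by a path $c$ of length at most $R$ lying over the interior of $W$. Then their preimages are joined by a path over $Z^\circ$ whose length is bounded in terms of $L$ and $R$.*

*Proof.* Let $U$ be a neighbourhood of $c$, of small constant radius, which misses the preimage of $\mathcal V$. Its projection to $N'$ is at most $C(R)$-to-one. By (5.1), $\tilde f^{-1}(U)$ has volume at most $C(R)$.

Each point of $\tilde f^{-1}(c)$ is the centre of a ball of definite radius contained in $\tilde f^{-1}(U)$. Thus $\tilde f^{-1}(c)$ is covered by at most $C(R)$ such balls.

The preimages of $y$ and $y'$ lie in one component of the compact set $\tilde f^{-1}(c)$. Otherwise some relatively compact open set would contain the first but not the second, and have frontier disjoint from $\tilde f^{-1}(c)$. The degree of $\tilde f$ on that set would be constant along $c$. Yet it would be one at $y$ and zero at $y'$.

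A chain of the covering balls now gives the required path. ∎

### 5.3. Matching the tubes

Since $f^{-1}(Y)$ is uniformly dense in $Z^\circ$, the image $f(Z^\circ)$ enters the tubes of $N'$ only to some bounded depth $d$. Call a tube of $N'$ *deep* if its radius exceeds $d+1$.

The core of a deep tube $T'$ is in the image of $f$. Its preimages can only lie in a large tube $T$ whose core is sent by $\rho$ to that of $T'$. There is at most one such $T$, which we call the *partner* of $T'$.

All the preimages of the core lie in $T$, and $f$ has degree one. Hence $f|_{\partial T}$, followed by radial projection to $\partial T'$ in the cyclic cover, has degree one. In particular it is onto. By Lemma 5.2, every tube of $Z$ which is not a partner has bounded radius.

Remove the lifts of the deep tubes from $\tilde Z'$, and those of their partners from $\tilde Z$. Give the two remainders their path metrics. The tubes which have not been removed have bounded radius, so they change these metrics only by a uniform quasi-isometry.

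The Lipschitz bound for $f$, Lemma 5.3 and the two density statements now show that $f$, followed by radial projection, gives a uniform equivariant quasi-isometry between the remainders. It carries each cylinder $\partial\tilde T$ to within bounded Hausdorff distance of $\partial\tilde T'$.

The distance in a remainder between two points of one of these cylinders equals their flat distance on the cylinder. To see this, develop into $\mathbb H^3$ and use the nearest point retraction onto the tube. We thus have a uniform equivariant quasi-isometry $\varphi:\partial\tilde T\to\partial\tilde T'$ of flat cylinders.

The circumferences of the two cylinders are comparable, since each is comparable to the least diameter of a set separating the two ends. So the radii $R$ and $R'$ of the tubes differ by a bounded amount.

Write a point of $\tilde T$ as $(u,t)$, where $u\in\partial\tilde T$ and $t$ is the depth. Up to bounded additive and multiplicative errors, the distance from $(u,t)$ to $(u',t')$ is
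$$\min_{\max(t,t')\le\tau\le R}\big(2\tau-t-t'+e^{-\tau}d(u,u')\big).$$
Therefore $(u,t)\mapsto(\varphi(u),\min(t,R'))$ is a uniform equivariant quasi-isometry $\tilde T\to\tilde T'$.

Together these maps give an equivariant map $\tilde Z\to\tilde Z'$. It and its coarse inverse are uniformly coarsely Lipschitz on each piece, and the tubes are uniformly separated. It is therefore a uniform quasi-isometry. This completes the proof of Theorem 1. ∎

## 6. Conclusion

To pass from compact pieces to ends we use the following result.

**Theorem B** [Brooks]. *Every convex cocompact hyperbolic 3-manifold is a geometric limit of closed hyperbolic 3-manifolds.*

By [Br], arbitrarily small deformations admit arbitrarily fine circle packings of the conformal boundary. Cutting along the planes of the packing and of its dual, and doubling twice, gives manifolds of finite volume. Long Dehn fillings then close them up.

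*Proof of Theorem 2.* Choose compact convex submanifolds $M_k\subset N$ containing the $k$-neighbourhood of $M_0$ and bounded by Epstein surfaces of hyperbolic metrics. Their boundaries are strictly convex and have negative intrinsic curvature.

By Theorem B, there are embeddings of $M_k$ into closed hyperbolic manifolds $\hat N_k$ which preserve these two properties and whose distortion tends to one. Let $Z_k$ be the component of $\hat N_k-\operatorname{Int}M_0$ adjacent to $S$. Its boundary is $2L$-bounded for large $k$.

The manifold $Z_k$ is homeomorphic to a component of $\hat N_k-\operatorname{Int}M_k$. By Alexander–Berg–Bishop [ABB], a compact Riemannian manifold with boundary is negatively curved in the sense of Alexandrov if its interior and its boundary both have negative sectional curvature. Hence $Z_k$ is atoroidal. It is irreducible, since a ball in $\hat N_k$ cannot contain the $\pi_1$-injective submanifold $M_k$.

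The surface $S$ is incompressible in $Z_k$. Indeed, a null-homotopy in $Z_k$ would lift to the cover of $\hat N_k$ corresponding to $M_k$, and would lie in the product end bounded by $S$.

Theorem 1 gives equivariant $K$-quasi-isometric embeddings $\Psi_k:\tilde Z_k\to\mathbb H^3$. The subgroup $\pi_1(S)$ acts on the target as a quasi-Fuchsian group $Q(m,Y_k)$. The image of $\Psi_k$ lies in the universal cover of $Q^+(m,Y_k)$, because the limit set of the whole group misses the component uniformising $m$.

Larger and larger balls of $\tilde Z_k$ are identified with balls of $\tilde E$, with distortion tending to one. After normalising and passing to a limit, we obtain an equivariant $K$-quasi-isometric embedding
$$\Psi:\tilde E\to\mathbb H^3.$$
Orbits of $\pi_1(S)$ are quasi-isometrically embedded in $\tilde E$, though not uniformly. The limit representation is therefore quasi-Fuchsian, say $Q(m,Y)$. The image of $\Psi$ lies in the universal cover of $Q^+(m,Y)$.

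Near each point of the conformal boundary $\tilde X$, the space $\tilde E$ contains an isometrically embedded half-space of $\mathbb H^3$. The boundary extension of $\Psi$ is therefore injective and locally quasi-conformal on $\tilde X$, with dilatation depending only on $K$.

Its image on $\tilde X$ misses the limit set of $\pi_1(S)$, so it lies in the component uniformising $Y$. The extension descends to a locally injective map $X\to Y$ respecting the markings, which is a homeomorphism. Thus the Teichmüller distance from $X$ to $Y$ is bounded.

The image of $\Psi$ is uniformly quasi-convex and accumulates on the whole of that component. It is therefore uniformly dense in the convex hull of the component's closure, which is the universal cover of $Q^+(m,Y)$.

Finally, the quasi-conformal conjugacy from $Q(m,Y)$ to $Q(m,X)$ extends to a uniform equivariant quasi-isometry of $\mathbb H^3$. It carries this hull to within bounded Hausdorff distance of the corresponding hull for $X$. ∎

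*Proof of Corollary 3.* An equivariant $K$-quasi-isometry changes stable translation lengths by a factor at most $K$. The stable translation length of $\gamma$ on the universal cover of $Q^+(m,X)$ is $\ell_{Q(m,X)}(\gamma)$.

Its stable translation length on $\tilde E$ is at least $\ell_N(\gamma)$, since the developing map is 1-Lipschitz. Equality holds when $\gamma$ is freely homotopic in $E$ to a closed geodesic of $N$. ∎

*Proof of Corollary 4.* The sequence $(q(m_n))$ is bounded if and only if there are points of $\mathbb H^3$ which the generators move a bounded distance. By nearest point projection, these points can be taken in the convex hulls. Theorem 1 transfers this condition, in both directions, to the universal covers of the $Z_n$. ∎

## References

[ABB] S. Alexander, I. Berg, R. Bishop, *Geometric curvature bounds in Riemannian manifolds with boundary*, Trans. Amer. Math. Soc. 339 (1993).

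[BB] J. Brock, K. Bromberg, *On the density of geometrically finite Kleinian groups*, Acta Math. 192 (2004).

[BBB] M. Bridgeman, J. Brock, K. Bromberg, *Schwarzian derivatives, projective structures, and the Weil–Petersson gradient flow for renormalized volume*, Duke Math. J. 168 (2019).

[BBCL] J. Brock, K. Bromberg, R. Canary, C. Lecuire, *Convergence and divergence of Kleinian surface groups*, arXiv:1407.4439.

[BCG] G. Besson, G. Courtois, S. Gallot, *Entropies et rigidités des espaces localement symétriques de courbure strictement négative*, Geom. Funct. Anal. 5 (1995).

[BCM] J. Brock, R. Canary, Y. Minsky, *The classification of Kleinian surface groups, II*, Ann. of Math. 176 (2012).

[BMNS] J. Brock, Y. Minsky, H. Namazi, J. Souto, *Bounded combinatorics and uniform models for hyperbolic 3-manifolds*, J. Topol. 9 (2016).

[Bo] B. Bowditch, *The ending lamination theorem*, manuscript.

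[Br] R. Brooks, *Circle packings and co-compact extensions of Kleinian groups*, Invent. Math. 86 (1986).

[FSV] P. Feller, A. Sisto, G. Viaggi, *Uniform models and short curves for random 3-manifolds*, preprint (2019).

[Gu] V. Guirardel, *Actions of finitely generated groups on $\mathbb R$-trees*, Ann. Inst. Fourier 58 (2008).

[HJ] U. Hamenstädt, F. Jäckel, *Stability of Einstein metrics and effective hyperbolization in large Hempel distance*, arXiv:2206.10438.

[Ka] M. Kapovich, *Hyperbolic manifolds and discrete groups*, Birkhäuser, 2001.

[KLO] I. Kim, C. Lecuire, K. Ohshika, *Convergence of freely decomposable Kleinian groups*, Invent. Math. 204 (2016); arXiv:0708.3266.

[Le] C. Lecuire, *The Double Limit Theorem and its legacy*, arXiv:2111.13002.

[Mi] Y. Minsky, *The classification of Kleinian surface groups, I*, Ann. of Math. 171 (2010).

[MS] J. Morgan, P. Shalen, *Degenerations of hyperbolic structures, III*, Ann. of Math. 127 (1988).

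[Na] H. Namazi, *Heegaard splittings and hyperbolic geometry*, thesis, Stony Brook, 2005.

[Sa] P. Samuel, *À propos du théorème des unités*, Bull. Sci. Math. 90 (1966).
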